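\documentclass[11pt,a4paper]{amsart}
\usepackage[width=16.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb,stmaryrd,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\wick}[1]{\llbracket #1\rrbracket}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{Ising universality for $\Phi^4_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical $\Phi^4_2$ field on the plane converges at large distances to the magnetization field of the critical Ising model. In particular $\eta=1/4$, and Zamolodchikov's $c$-function decreases from $1$ to $1/2$. Lorentz covariance and the stress tensor show that every scaling limit is conformal with central charge $c<1$. A correlation inequality for two perpendicular mirrors then forces a null vector at level two, and this identifies the limit.
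\end{abstract}

\keywords{Constructive quantum field theory, universality, conformal invariance, stress tensor, correlation inequalities.}

\maketitle

\section{Introduction}

Let $\vartheta$ be the Gaussian measure on $\mathcal S'(\R^2)$ with covariance $(1-\Delta)^{-1}$, and let $\wick{\cdot}$ denote Wick ordering with respect to $\vartheta$. Let $\vartheta_\Lambda$ be the same Gaussian measure with Dirichlet conditions on the boundary of a centered square $\Lambda$. For $\lambda>0$ and $\mu\in\R$, the $\Phi^4_2$ measure $\nu=\nu_\mu$ is the limit as $\Lambda\uparrow\R^2$ of
\[
\nu_\Lambda(\dd\phi)=\frac1{Z_\Lambda}\exp\Big(-\int_\Lambda\wick{V(\phi)-\tfrac12\phi^2}\Big)\vartheta_\Lambda(\dd\phi),\qquad V(\phi):=\lambda\phi^4+\tfrac12\mu\phi^2 .
\]
We write $S_n$ for its moments and $S_2(z,w)=G(|z-w|)$. The critical point is
\[
\mu_c:=\inf\Big\{\mu:\ \chi(\mu):=\int_{\R^2}G(|z|)\,\dd^2z<\infty\Big\}.
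\]

The small scales of this model are well understood. They are controlled by the classical constructive theory \cite{GJ} and, in dimensions two and three, by the variational method of Barashkov and Gubinelli \cite{BG}, which follows Wilson's renormalization flow as the ultraviolet cutoff is removed. This paper concerns the other end of the flow. The renormalization group predicts that at $\mu_c$ the flow leads from the free field to the Ising fixed point, and numerical work supports this \cite{RV}. By scaling, all $\lambda>0$ give the same critical theory, so the problem has no small parameter. Our main result confirms the prediction.

\begin{theorem}\label{th:main}
Let $\lambda>0$ and $\mu=\mu_c$. For every even $n$, locally uniformly in distinct points $z_1,\dots,z_n$,
\begin{equation}\label{eq:ising}
\lim_{R\to\infty}\frac{S_n(Rz_1,\dots,Rz_n)}{G(R)^{n/2}}=I_n(z):=\Big(2^{-n/2}\sum_{\substack{s\in\{\pm1\}^n\\ s_1+\dots+s_n=0}}\ \prod_{i<j}|z_i-z_j|^{s_is_j/2}\Big)^{1/2}.
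\end{equation}
In particular $G(r)=r^{-1/4}\ell(r)$ with $\ell$ slowly varying at infinity. The field $G(R)^{-1/2}\phi(R\,\cdot)$ converges in law in $\mathcal S'(\R^2)$ to the critical Ising magnetization field.
\end{theorem}

The functions $I_n$ are the scaling limits of the critical Ising spin correlations \cite{CHI,Du}. Up to normalization they are the moments of the field constructed in \cite{CGN}. The proof also determines the infrared central charge. Let $T$ be the component $-2\pi(\partial\phi)^2$ of the stress tensor, defined in Proposition~\ref{prop:T}.

\begin{corollary}\label{cor:c}
At $\mu=\mu_c$ the function $c(r):=2r^4\av{T(ir)T(0)}$ is non-increasing, with $c(0+)=1$ and $c(\infty)=1/2$.
\end{corollary}

We do not prove that $\ell$ has a limit. We also do not treat domains with boundary, or $d=3$.

The phase transition of $\Phi^4_2$ is due to Glimm, Jaffe and Spencer \cite{GJS}. McBryan and Rosen \cite{MR} showed that the mass goes continuously to zero, and Bauerschmidt and Dagallier \cite{BD} proved a log-Sobolev inequality throughout the phase of finite susceptibility. To our knowledge, neither the value of $\eta$ nor the critical scaling limit had been determined. For lattice models close to the solvable Ising model, universality was proved for energy correlations in \cite{GGM,AGG}, for boundary spins in \cite{CGG}, and for bulk spins in the recent preprint \cite{OAI}. All these results are perturbative. Without a smallness condition, Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW} obtained asymptotic Pfaffian relations for finite range Ising models, but no exponents.

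The proof has two parts. The first makes rigorous, for this model, a well-known line of reasoning. The $c$-theorem of Zamolodchikov \cite{Za} makes the stress tensor holomorphic at large distances (see also \cite{Po}). The argument of L\"uscher and Mack \cite{LM} then gives a Virasoro algebra, and since $c<1$ the theorem of Friedan, Qiu and Shenker \cite{FQS} applies. What is missing from this reasoning is a set of estimates uniform in the scale. We get them from a simple observation: a boost turns any energy bound at unit scale for a field of spin $s$ into a bound $R^{-s}$ at scale $R$. For the stress tensor this is the right power.

At this stage every unitary minimal model is still a candidate, and the second part uses the quartic interaction to choose among them. We fold the plane along both axes and apply the change of variables of Ellis and Monroe \cite{EM} to the four sheets. The resulting positivity forces two explicit operators on the level two descendants of the field to commute, which is possible only if there is a null vector. The one-mirror inequality of Schrader and Messager--Miracle-Sol\'e \cite{Sc,MM} removes the remaining alternatives. Reflection inequalities of this kind are classical (see also \cite{He}). What is new is their use to produce a null vector.

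Section~\ref{sec:T} introduces the stress tensor. Section~\ref{sec:bounds} proves that $c<1$ and that $G$ decays polynomially. Section~\ref{sec:conf} establishes conformal invariance, Section~\ref{sec:mirrors} finds the null vector, and Section~\ref{sec:conv} proves Theorem~\ref{th:main}. The analytic and probabilistic estimates used along the way are postponed to Sections~\ref{sec:analytic} and~\ref{sec:stoch}. The Appendix lists the known results (A1)--(A7) on which we rely.

\medskip
\noindent\textbf{Conventions.} We identify $\R^2$ with $\mathbb C$, write $z=x+iy$ and $\partial=\partial_z$, and regard $y$ as Euclidean time. The coupling $\lambda$ is fixed. Constants $C,N$ may change from line to line and are uniform in $\mu\in[\mu_c,\mu_c+1]$.

\section{The stress tensor}\label{sec:T}

Let $\mathcal H$ be the Osterwalder--Schrader Hilbert space of $\nu$, with vacuum $\Omega$, Hamiltonian $H$ and momentum $P$. Put
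\[
P_\pm:=\tfrac12(H\pm P)\geq0,\qquad \Gamma(a,b):=e^{-aP_+-bP_-}.
\]
With $\phi_\varepsilon$ a radial mollification of $\phi$, define
\[
T:=\lim_{\varepsilon\to0}-2\pi(\partial\phi_\varepsilon)^2,\qquad \bar T:=\lim_{\varepsilon\to0}-2\pi(\dbar\phi_\varepsilon)^2,\qquad \Theta:=\pi\wick{V(\phi)}+\tfrac18\wick{V''(\phi)} .
\]
A \emph{field} is one of $\phi,\Theta,T,\bar T$, of spins $0,0,2,-2$, or one of their derivatives. Applying $\partial$ raises the spin by one and applying $\dbar$ lowers it. The following facts concern only short distances and are proved in Section~\ref{sec:stoch}.

\begin{proposition}\label{prop:T}
The correlation functions of the fields exist at distinct points. They are smooth, symmetric, Euclidean covariant, and reflection positive for the involution $A(z)^\dagger=A(\bar z)$. Each field, placed at the origin, defines a quadratic form on $\mathcal H$, and the following hold.
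\begin{enumerate}[i.]
\item $\|e^{-aH}Ae^{-aH}\|\leq Ca^{-N}$ for $0<a\leq1$.
\item $\dbar T+\partial\Theta=0$ away from other insertions, that is, $[P_-,T]=[P_+,\Theta]$.
\item Let $X$ be a product of fields of spins $s_j$ at points $w_j$. For any circle with center $a$ avoiding these points,
\begin{equation}\label{eq:ward}
\frac1{2\pi i}\oint\big\langle[(z-a)T\,\dd z+(\bar z-\bar a)\bar T\,\dd\bar z]\,X\big\rangle=\sum_{w_j\ \mathrm{inside}}\big[(w_j-a)\partial_j-(\bar w_j-\bar a)\dbar_j+s_j\big]\av X .
\end{equation}
\item There is $C_\lambda>0$ such that, in operator norm as $y\downarrow0$,
\[
e^{-H}\big(y^4Te^{-yH}T-\tfrac12\big)e^{-H}\to0,\qquad e^{-H}\big(|\log y|^{-4}\Theta e^{-yH}\Theta-C_\lambda\big)e^{-H}\to0 .
\]
\end{enumerate}
\end{proposition}

Bound (i) gives the growth condition in the reconstruction theorem \cite{OS}. So the fields are relatively local Wightman fields. We use two consequences.

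\emph{Locality.} Suppose the points $x_j+iy_j$ are at mutual distances at least $d$. By local commutativity and the edge-of-the-wedge theorem, a correlation function is holomorphic in the times on the polydisc of radius $d/10$ around $(y_j)_j$. Wherever the real parts of the times are distinct, it equals the corresponding ordered product of operators.

\emph{Boosts.} For $\kappa>0$ there is a unitary $U_\kappa$ fixing $\Omega$, with $U_\kappa P_\pm U_\kappa^{-1}=\kappa^{\pm1}P_\pm$ and $U_\kappa AU_\kappa^{-1}=\kappa^sA$ for $A$ of spin $s$. Taking $\kappa=1/a$ gives
\begin{equation}\label{eq:boost}
\|\Gamma(a,b)A\,\Gamma(a,b)\|=a^{-s}n_A(ab),\qquad n_A(r):=\|\Gamma(1,r)A\,\Gamma(1,r)\| .
\end{equation}
Since $P_-\geq0$, the function $n_A$ is non-increasing. In particular
\begin{equation}\label{eq:Tbound}
\|\Gamma(a,b)T\,\Gamma(a,b)\|\leq Ca^{-2},\qquad\|\Gamma(a,b)\bar T\,\Gamma(a,b)\|\leq Cb^{-2}\qquad\text{whenever }ab\geq1 .
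\end{equation}
In the same way
\begin{equation}\label{eq:cfun}
\av{\Omega,T\,\Gamma(a,b)T\Omega}=c(\sqrt{ab})/(2a^4).
\end{equation}
So $c(r)$ is non-increasing, and $c(0+)=1$ by (iv). This is the $c$-theorem.

\section{Bounds}\label{sec:bounds}

We first show that the central charge drops by a fixed amount in every state of low energy.

\begin{lemma}\label{lem:c}
There are $c_*<1$ and $\varepsilon_*>0$ with the following property. If $a\geq1$ and $\psi$ is a unit vector with spectral support in $\{H\leq\varepsilon_*/a\}$, then $2a^4\av{\psi,Te^{-aH}T\psi}\leq c_*$.
\end{lemma}

\begin{proof}
Suppose not, and boost the offending vectors by $U_{1/a}$. We obtain parameters $\mu_k$, numbers $a_k\geq1$ and unit vectors $\psi_k$ whose spectral supports shrink to the origin, such that
\[
F_k(b):=\av{\psi_k,T\,\Gamma(1,b)T\psi_k}\quad\text{satisfies}\quad\liminf_kF_k(1)\geq\liminf_kF_k(a_k^2)\geq\tfrac12 .
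\]
For fixed $b$, another boost turns $\Gamma(1,b)$ into $e^{-\sqrt bH}$. So (iv) gives $\lim_{b\to0}\limsup_kF_k(b)=1/2$. By monotonicity $F_k(b)\to1/2$ for all $b\in(0,1]$, and therefore $P_-e^{-H}T\psi_k\to0$.

By (i) and (ii) we get $P_+e^{-H}\Theta\psi_k\to0$. Using (i) to control high energies, it follows that for each fixed $y$
\[
\av{\psi_k,\Theta\,\Gamma(y,y)\Theta\psi_k}-\av{\psi_k,\Theta\,\Gamma(1/y,y)\Theta\psi_k}\to0 .
\]
The limit superior of the second term is bounded uniformly in $y$, by a boost and (i). By (iv) the first term is of order $|\log y|^4$ for small $y$. This is a contradiction.
\end{proof}

A free massless boson has $c=1$, so Lemma~\ref{lem:c} should prevent $\partial\phi$ from surviving at large distances as a current. The next result makes this quantitative.

\begin{proposition}\label{prop:decay}
There is $\varepsilon_0>0$ such that $G(r)\leq Cr^{-\varepsilon_0}$ for $r\geq1$ and $\mu\in[\mu_c,\mu_c+1]$.
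\end{proposition}

\begin{proof}
Let $J=\partial\phi$ and $n=n_J$. By reflection positivity $G$ is decreasing and convex, so
\[
-G'(r)/r\leq G''(r)-G'(r)/r=4\av{\Omega,Je^{-rH}J\Omega}\leq16\,r^{-2}n(r^2/4)^2 .
\]
For $\mu>\mu_c$ we have $G(\infty)=0$, and $G_\mu\uparrow G_{\mu_c}$ as $\mu\downarrow\mu_c$ by (A3). So it is enough to show that $n$ decays like a power, uniformly in $\mu$. Assume it does not.

\textbf{Step 1.} (Choice of scales.) There are $\mu_k$ and $r_k$ such that $r^{1/k}n(r)$ attains its maximum over $[1,r_k]$ at $r_k$, and this maximum is at least $k$. Then $r_k\geq(k/C)^k$. Put $R_k^2=r_k/k$. The functions $n(sR_k^2)/n(R_k^2)$ tend to $1$ uniformly for $s\in[1/k,k]$, and are at most $Cs^{-N}$ for $s\leq1$.

In the $k$-th theory, multiply $P_\pm$ by $R_k$, multiply $T$ and $\bar T$ by $R_k^2$, and multiply $J$ by $R_k/n(R_k^2)$. Pass to the Hilbert ultraproduct, restricted to the closure of the vectors of bounded energy. There \eqref{eq:Tbound} and $\|\Gamma(a,b)J\,\Gamma(a,b)\|\leq1/a$ hold for all $a,b>0$.

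Let $\mathcal H_0=\ker P_-$. The compression of $\bar T$ to $\mathcal H_0$ vanishes, as we see by letting $b\to\infty$. The compression of $J$ does not vanish. Indeed $\|\Gamma(1,k)J\,\Gamma(1,k)\|\to1$, and for bounded $\psi_k$ the sequence $\Gamma(1,k)\psi_k$ represents a vector of $\mathcal H_0$.

\textbf{Step 2.} (A chiral theory, in the spirit of \cite{Bu}.) For $\kappa\geq1$, the data $(P_+,\kappa P_-,T,J,\kappa^2\bar T)$ arise from a further change of scale by $\sqrt\kappa$ and a boost. So they satisfy locality and \eqref{eq:ward}, and for large $k$ they satisfy (i) with constants independent of $\kappa$.

Form their correlation functions between two vectors of $\mathcal H_0$ of bounded energy. By Lemma~\ref{lem:group} these functions and their derivatives are bounded, uniformly in $\kappa$, by inverse powers of the distances between the points. Let $\kappa\to\infty$. At distinct times the functions converge to ordered products of the compressions to $\mathcal H_0$, and these products are holomorphic.

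Hence the compressed fields $T,J$ have symmetric meromorphic correlation functions, with poles only on the diagonals. Moreover \eqref{eq:ward} holds without the $\bar T$ term. By the bounds of Step 1, the order of a pole is at most the sum of the two spins, and the coefficient of that order is a bounded operator. Varying the center in \eqref{eq:ward}, we find
\begin{gather*}
T(z)J(w)=\frac{Q(w)}{(z-w)^3}+\frac{J(w)}{(z-w)^2}+\frac{\partial J(w)}{z-w}+\cdots,\\
J(z)J(w)=-\frac{K(w)}{(z-w)^2}+\cdots,\qquad T(z)T(w)=\frac{\mathbf c(w)}{2(z-w)^4}+\cdots .
\end{gather*}
Here $Q,K,\mathbf c$ are bounded, $K\geq0$, and $\mathbf c\leq c_*$ by Lemma~\ref{lem:c}.

\textbf{Step 3.} (Constants.) We claim that if $A(z)A^\dagger(w)$ has no pole, then $A(z)$ does not depend on $z$ (compare \cite{Bo}). Smear $A$ along the real axis with a function whose Fourier transform has compact support, chosen so that the resulting operator $B$ strictly lowers the energy. On vectors of bounded energy, $B$ commutes with $B^\dagger$ and is locally nilpotent. If $B^j\psi=0$ with $j\geq2$, then $\|B^\dagger B^{j-1}\psi\|=\|B^j\psi\|=0$, and so $B^{j-1}\psi=0$. Thus $B=0$. The same argument applies to $A^\dagger$, which proves the claim.

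Since $K$ and $Q$ are bounded, the claim shows that they are constant. Hence they commute with $P_+$, $T$ and $J$. By symmetry $J(z)J(w)$ then has no simple pole.

If $K=0$, the claim shows that $J$ is constant. Then $T(z)J(w)$ has no pole at $z=w$, and Step 2 gives $J=0$. This contradicts Step 1, so $K\neq0$.

\textbf{Step 4.} (Coset construction \cite{GKO}.) Restrict to a nonzero spectral subspace $\{K\geq\varepsilon\}$ and put $J'=K^{-1/2}J$. Let $-2S(w)$ be the constant term in the expansion of $J'(z)J'(w)$. Wick's rule and Step 2 show that both $S(z)S(w)$ and $T(z)S(w)$ have leading term $\frac12(z-w)^{-4}$. So for a unit vector $\psi$ of bounded energy in this subspace,
\[
0\leq\lim_{y\downarrow0}2(2y)^4\av{\psi,(T-S)(iy)\,(T-S)(-iy)\psi}=\av{\psi,\mathbf c\,\psi}-1\leq c_*-1 .
\]
This is impossible.
\end{proof}

\section{Conformal invariance}\label{sec:conf}

From here to the end of Section~\ref{sec:conv} we take $\mu=\mu_c$. Put
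\[
\sigma_R(z)=G(R)^{-1/2}\phi(Rz),\qquad T_R(z)=R^2T(Rz),\qquad\bar T_R(z)=R^2\bar T(Rz).
\]
Call $R\geq1$ \emph{admissible} if $G(sR)\leq s^{-\pi}G(R)$ for all $s\leq1$. Any irrational number in $(2,4)$ would do in place of $\pi$. Since $\chi(\mu_c)=\infty$, the function $r^\pi G(r)$ is unbounded, so there are arbitrarily large admissible scales.

By Lemma~\ref{lem:halving}, every sequence of admissible scales tending to infinity has a subsequence along which all correlation functions of $\sigma_R,T_R,\bar T_R$ converge in $C^\infty$ at distinct points. Denote the limit by $\av\cdot_\infty$, its fields by $\sigma,T,\bar T$, and its two-point function by $G_\infty$. The limit has at most polynomial singularities. It inherits Euclidean covariance, reflection positivity, the spectrum condition and \eqref{eq:ward}.

An \emph{insertion} $O(w)$ is obtained from $1$, or from a field at $w$, by taking derivatives and by integrating $T,\bar T$ over arbitrarily small circles around $w$. It is \emph{null} if all its correlation functions vanish. We use a form of the Reeh--Schlieder theorem.

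\begin{lemma}\label{lem:RS}
If the two-point function of $O$ and $O^\dagger$ vanishes, then $O$ is null.
\end{lemma}

\begin{proof}
Rotate so that no other point has the same time as $O$. Translate all later points horizontally by $x$, and all earlier points by $x'$. By the spectrum condition the correlation function is real analytic in $x$ and in $x'$ separately. When both are large, a vertical line separates $O$ from the other points, and the Schwarz inequality for that line gives zero.
\end{proof}

Write $c_m=1-6/(m(m+1))$, and let $L(c,h)$ be the irreducible highest weight Virasoro module.

\begin{lemma}\label{lem:vir}
The functional $\av\cdot_\infty$ is a finite convex combination of reflection positive functionals $\av{\Pi\,\cdot}_\infty/\av\Pi_\infty$, where each $\Pi$ is an insertion that does not depend on its position. Each of these components has the following properties.
\begin{enumerate}[a)]
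\item $T$ and $\bar T$ generate commuting Virasoro algebras, with central charges $c,\bar c\in\{c_m:m\geq2\}$.
\item $\sigma$ is a finite sum of primary insertions $\sigma_h$ of weights $(h,h)$, with $h$ rational and $0\leq4h<\pi$.
\item The correlation functions of $\sigma_h,T,\bar T$ are M\"obius covariant.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} (Holomorphy.) The rescaled version of \eqref{eq:cfun} converges to $c(\infty)/(2a^4)$, which does not depend on $b$. So $\dbar T$ is null, and likewise $\partial\bar T$. The vector $e^{-rH}T\Omega$ has norm $Cr^{-2}$, and is therefore orthogonal to $\ker H$. By the Schwarz inequality, $\av{T(z)X}_\infty$ is a rational function of $z$ which is $o(z^{-2})$ at infinity. It has no pole at an insertion $\bar T(w)$, because it is antiholomorphic in $w$.

Define $(L_nO)(w)=\frac1{2\pi i}\oint(z-w)^{n+1}T(z)O(w)\,\dd z$, and define $\bar L_n$ similarly. By \eqref{eq:ward}, $L_{-1}=\partial$, $\bar L_{-1}=\dbar$, and $L_0-\bar L_0$ is the spin.

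The insertion $L_nT$ is holomorphic of spin $2-n$, so its two-point function is a multiple of $(z-w)^{2n-4}$. This function must stay bounded at large distances. Hence $L_nT$ is null for $n>2$, and $\mathbf c:=2L_2T$ does not depend on its position. Symmetry of $T(z)T(w)$ then gives $L_1T=0$. These are the Virasoro relations, with central element $\mathbf c$.

\textbf{Step 2.} (Components.) On the Hilbert space of the limit we have $0\leq\mathbf c\leq c_*$. To see this, write
\[
\av{\Psi,\mathbf c\Psi}=\lim_{\rho\to0}2\rho^4\av{\Psi,Te^{-\rho H}T\Psi}
\]
for $\Psi$ created by insertions at strictly negative times, and apply Lemma~\ref{lem:c} with $a=\rho R$. By \eqref{eq:Tbound}, rescaled energies above $\varepsilon_*/\rho$ contribute an amount exponentially small in $1/\rho$.

The correlation functions of $T$ alone are determined by their poles. They are therefore those of the Virasoro vacuum, averaged over the spectral measure of $\mathbf c$ in $\Omega$. Since we may insert squares of polynomials in $\mathbf c$, the vacuum form is nonnegative at each point of the support of this measure. By (A4) the support lies in the finite set $\{c_m\leq c_*\}$. The same holds for $\bar{\mathbf c}$. So the joint spectral projections $\Pi$ are polynomials in $\mathbf c,\bar{\mathbf c}$. Fix one of them.

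\textbf{Step 3.} (Decomposition of $\sigma$.) Insertions modulo null insertions form a Virasoro module. By Lemma~\ref{lem:RS}, each of its vectors is killed by $L_n$ for large $n$, and vectors of norm zero in the vacuum module give null insertions. So this is a weak $L(c,0)$-module. By (A5), $\sigma=\sum_h\sigma_h$ is a finite sum of eigenvectors of $L_0$, with rational eigenvalues $h\geq0$. Each $\sigma_h$ is Hermitian, and $\bar L_0\sigma_h=h\sigma_h$ because $L_0\sigma=\bar L_0\sigma$.

The decay $o(z^{-2})$ gives $\av{\sigma_h(z)\sigma_{h'}(0)}=a_{hh'}|z|^{-2h-2h'}$, with $a_{hh}>0$ unless $\sigma_h$ is null. Admissibility forces $4h<\pi$. For $n\geq1$ the vector $L_n\sigma_h$ then has negative weight, so it vanishes. The same applies to $\bar L_n\sigma_h$.

\textbf{Step 4.} (The point at infinity.) Integrals of $T$ over large circles act on the functional $\av\cdot$ and generate another weak $L(c,0)$-module. By Step 1 this is a highest weight module of weight $0$. By (A5) it is irreducible, so its level one vector vanishes. This says that $\av{T(z)X}=O(z^{-4})$, which gives M\"obius covariance.
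\end{proof}

\begin{theorem}\label{th:conf}
There is $h>0$ such that $-rG'(r)/G(r)\to4h$ as $r\to\infty$, and all large scales are admissible. In every component of every limit, $\sigma$ is primary of weights $(h,h)$, and the correlation functions of $\sigma$ agree with those of $\av\cdot_\infty$.
\end{theorem}

\begin{proof}
M\"obius covariance makes the matrix $a_{hh'}$ diagonal. So every limit along admissible scales satisfies
\begin{equation}\label{eq:mixture}
G_\infty(r)=\sum_ha_hr^{-4h},\qquad a_h\geq0,\qquad\sum_ha_h=1,\qquad4h\in\mathbb Q\cap[0,\pi).
\end{equation}
In particular $r^\pi G_\infty(r)$ has positive derivative. By compactness, $r^\pi G(r)$ increases on $[R,2R]$ for every large admissible $R$. Hence all large scales are admissible.

Let $\eta(t)=-\frac{\dd}{\dd t}\log G(e^t)$. By \eqref{eq:mixture}, any limit point of $(\eta(t),-\eta'(t))$ consists of the mean and the variance of a probability measure on the rationals. If $\eta$ did not converge, it would cross some irrational level with $\eta'\geq0$ at arbitrarily large times. That would produce such a measure with zero variance and irrational mean, which is absurd.

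So $\eta(t)\to4h$ for some $h$, and $h>0$ by Proposition~\ref{prop:decay}. Thus $G_\infty(r)=r^{-4h}$, and $\sigma_{h'}$ is null for $h'\neq h$.

Since $G_\infty(r)\to0$, the correlation functions of $\sigma$ cluster, by (A1). The vector $\Pi\Omega$ is translation invariant. Therefore $\av{\Pi X}_\infty=\av\Pi_\infty\av X_\infty$ for every product $X$ of $\sigma$'s.
\end{proof}

Since $G$ has only a logarithmic singularity at $0$, we also get, for every $\varepsilon>0$,
\begin{equation}\label{eq:potter}
G(sR)/G(R)\leq C_\varepsilon s^{-4h-\varepsilon},\qquad s\leq1\leq R .
\end{equation}

\section{Two mirrors}\label{sec:mirrors}

Fix a limit and one of its components, and write it as $\av\cdot$. Since $h>0$, we have $c=c_m$ with $m\geq3$. Put $M=m(m+1)$.

We pass to radial quantization. M\"obius covariance turns reflection positivity for a line into reflection positivity for the unit circle. Let $\mathcal K$ be the resulting Hilbert space, and let $\mathcal D$ be the span of the vectors created by insertions in the disc. The maps $z\mapsto qz$ with $|q|<1$ are compositions of automorphisms of the disc and of time translations transported from the half-plane. So they act as contractions, and $D:=L_0+\bar L_0\geq0$.

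The modes satisfy $L_n^*=L_{-n}$ on $\mathcal D$. They act on the span $\mathcal F$ of the vectors $f(D)\Psi$, with $f\in C_c(\R)$ and $\Psi\in\mathcal D$, by $L_nf(D)\Psi=f(D+n)L_n\Psi$. This is again a weak $L(c,0)$-module, and likewise for the $\bar L_n$. By (A5), $\mathcal F$ is a direct sum of modules $L(c,p)\otimes L(\bar c,\bar p)$ with $p,\bar p$ in the Kac tables. In particular the spectrum of $D$ lies in $N_0^{-1}\mathbb N$ for some integer $N_0$.

By Lemma~\ref{lem:ope}, vectors of $\mathcal F$ can be inserted at any number of points, and operator product expansions can be made at several points at once. We write $\sigma$ also for the vector $\sigma(0)\Omega$.

\begin{lemma}\label{lem:arith}
None of the numbers $\frac14$, $1$, $4$ and $3c/(22-10c)$ is in the Kac table of $c$.
\end{lemma}

\begin{proof}
A Kac weight has the form $(k^2-1)/(4M)$, with $k=|r(m+1)-sm|$, $1\leq r\leq m-1$ and $1\leq s\leq m$.

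The values $\frac14$ and $4$ require $k^2=m^2+m+1$ and $k^2=(4m+2)^2-3$, and neither number is a square. The value $1$ requires $k=2m+1$, which forces $(r,s)=(1,-1)$ or $(m-1,m+2)$. The last value requires $k^2-1=M-11+55/(M+5)$, hence $M=50$, which is not of the form $m(m+1)$.
\end{proof}

Expand
\begin{gather}
\sigma(z+\tfrac\varepsilon2)\sigma(z-\tfrac\varepsilon2)=|\varepsilon|^{-4h}\sum_{p,\bar p}\varepsilon^p\bar\varepsilon^{\bar p}O_{p,\bar p}(z),\label{eq:ope}\\
\av{\sigma|\sigma(1)\sigma(z)|\sigma}=|z|^{-4h}\mathcal G(z),\qquad\mathcal G(z)=\sum_{p,\bar p}a_{p,\bar p}\,z^p\bar z^{\bar p}.\notag
\end{gather}
Here $p-\bar p\in\mathbb Z$, and $O_{p,\bar p}=0$ when $p-\bar p$ is odd. The coefficients $a_{p,\bar p}=a_{\bar p,p}$ are the squared norms of the homogeneous components of $\sigma(z)\sigma$.

The Griffiths and Gaussian inequalities give $1\leq\mathcal G(z)\leq1+C|z|^{4h}$ near $0$. Hence $O_{0,0}=1$, and the smallest positive value $d_0$ of $p+\bar p$ that occurs in $\mathcal G$ satisfies
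\begin{equation}\label{eq:d0lower}
d_0\geq4h .
\end{equation}

\begin{lemma}\label{lem:chiral}
We have $\bar c=c$. With $\Lambda:=(L_{-2}^2-\frac35L_{-4})\Omega$,
\[
O_{2,0}=aT,\qquad O_{4,0}=b\Lambda+b'\partial^2T,\qquad a=\frac{2h}c,\qquad b=\frac{2h(5h+1)}{c(5c+22)} .
\]
The antiholomorphic terms have the same coefficients.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:arith} there is no vector of weights $(1,0)$ and no primary vector of weights $(4,0)$. So $W:=O_{2,0}-aT$ is a Hermitian primary of weights $(2,0)$. Suppose that $W\neq0$.

The function $f(z)=\av{W|W(1)W(z)|W}$ is rational, with poles of order at most four, and $f(z)=f(1-z)=z^{-4}f(1/z)$. It therefore has the form
\[
f(z)=\gamma_0\big(1+z^{-4}+(1-z)^{-4}\big)+\gamma\,\frac{1-z+z^2}{z^2(1-z)^2},\qquad\gamma_0>0 .
\]
Thus $z^4f=\gamma_0+\gamma z^2+\gamma z^3+2(\gamma_0+\gamma)z^4+O(z^5)$.

To this order, $z^4f$ is also a nonnegative combination of the Virasoro blocks of weights $0$, $2$ and $3$. With $k(z)=z^2+z^3+\frac9{10}z^4$, the first two are
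\[
1+\frac8ck(z)+\frac{968\,z^4}{5c(5c+22)},\qquad k(z)+\frac{242\,z^4}{5(5c+44)} .
\]
Comparing the coefficients of $z^2$ and $z^3$ shows that weight $3$ is absent. In each of the two displayed blocks, the coefficient of $z^4$ is less than twice that of $z^2$. In $z^4f$ it is more than twice. This contradiction shows that $W=0$.

Now $2h^2/c=a_{2,0}=a_{0,2}=2h^2/\bar c$, so $\bar c=c$. All primaries of weights $(2,0)$ and $(3,0)$ are orthogonal to the product \eqref{eq:ope}. Hence $O_{4,0}$ descends from the vacuum. The value of $b$ follows from $\av{\sigma|\Lambda(1)|\sigma}=h^2+h/5$ and $\|\Lambda\|^2=c(5c+22)/10$.
\end{proof}

We come to the correlation inequalities. For $z$ in the open first quadrant put
\begin{gather*}
\delta(z)=\tfrac12\big[\sigma(\bar z)+\sigma(-\bar z)-\sigma(z)-\sigma(-z)\big],\\
B_1(z)=\sigma(z)\sigma(\bar z)+\sigma(-z)\sigma(-\bar z),\qquad B_2(z)=\sigma(z)\sigma(-z)+\sigma(\bar z)\sigma(-\bar z).
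\end{gather*}
Let $\mathcal B$ be the real algebra generated by the integrals of $B_1,B_2$ against test functions with compact support in the open quadrant.

\begin{lemma}\label{lem:ineq}
\begin{enumerate}[a)]
\item For distinct real $x_1,x_3$ and distinct $z_2,z_4$ in the upper half-plane,
\[
\big\langle\sigma(x_1)\sigma(x_3)[\sigma(z_2)-\sigma(\bar z_2)][\sigma(z_4)-\sigma(\bar z_4)]\big\rangle\geq0 .
\]
\item If $h<1/4$, then $\av{\delta(z)\delta(w)F^2}\geq0$ for $F\in\mathcal B$ and distinct $z,w$ in the quadrant, outside the support of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the lattice approximation of $\nu_\Lambda$, placed so that both axes pass between sites. For a site $z$ in the first quadrant, write $\phi_1,\dots,\phi_4$ for the field at $z,\bar z,-\bar z,-z$. Make the orthogonal change of variables
\[
2\phi_1=\alpha+\beta+\gamma-\delta,\quad2\phi_2=\alpha-\beta+\gamma+\delta,\quad2\phi_3=\alpha+\beta-\gamma+\delta,\quad2\phi_4=\alpha-\beta-\gamma-\delta .
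\]
Bonds inside the quadrants contribute the ferromagnetic terms $\alpha\alpha'+\beta\beta'+\gamma\gamma'+\delta\delta'$. Bonds across the axes, the mass terms, and $B_1,B_2$ are all linear combinations of $\alpha^2,\beta^2,\gamma^2,\delta^2$. Finally, $\sum_j\phi_j^4$ equals $-6\alpha\beta\gamma\delta$ plus a function of these squares.

Condition on the absolute values of all the new variables. Then $F$ is fixed, and the signs form a ferromagnet. The first Griffiths inequality gives $\E[\delta(z)\delta(w)F^2]\geq0$.

The smeared $B_j$ lie in the second Wiener chaos, and they converge in every $L^p$ along the lattice approximation. So the inequality holds for $\nu_\Lambda$. It passes to $\nu$, and then to the scaling limit, by dominated convergence. For the domination we use the Gaussian inequality and \eqref{eq:potter}, noting that $|z|^{-4h-\varepsilon}$ is locally square integrable when $h<1/4$. This proves b).

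For a), fold along the real axis only and use the variables $\phi(z)\pm\phi(\bar z)$. The same conditioning shows that every product of these variables has nonnegative expectation. Then let two of the points tend to the axis.
\end{proof}

\begin{lemma}\label{lem:d0}
We have $d_0\leq1$ and $h<1/4$.
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:ineq}a) take $x_1=0$, $x_3=1$, $z_2=x+iy$ and $z_4=-1/w$, with $w=iy'$ and $0<x<1$. The cross-ratio is $z_2+wz_2(1-z_2)+O(w^2)$, and the prefactors are even in $y$ and in $y'$. The term of order $yy'$ gives
\[
x(1-x)\,\partial_y^2\mathcal G(x)-(1-2x)\,\partial_x\mathcal G(x)\geq0 .
\]
On the real axis, $x\partial_y^2-\partial_x$ maps $z^p\bar z^{\bar p}$ to $-(p-\bar p)^2x^{p+\bar p-1}$. So as $x\downarrow0$ the left side is at most $-8a_{2,0}x+O(x^{d_0})$. Since $a_{2,0}>0$, we get $d_0\leq1$. Then $h\leq1/4$ by \eqref{eq:d0lower}, and Lemma~\ref{lem:arith} excludes equality.
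\end{proof}

The next result is the heart of the identification.

\begin{proposition}\label{prop:null}
The vectors $L_{-2}\sigma$ and $L_{-1}^2\sigma$ are linearly dependent.
\end{proposition}

\begin{proof}
Let
\[
u=(L_{-2}-\bar L_{-2})\sigma,\qquad v=(L_{-1}^2-\bar L_{-1}^2)\sigma .
\]
Both are eigenvectors of $D$ with eigenvalue $d_*=2h+2$. Let $\mathsf P$ be the projection onto this eigenspace. We must show that $u$ is a multiple of $v$.

\textbf{Step 1.} (A trace identity.) As $\rho\to0$, the vector $\rho^{-2}\delta(\rho z)\Omega$ tends to a nonzero multiple of $v$. Inversion in the unit circle preserves the quadrant. So by Lemma~\ref{lem:ineq}b), $\omega(F):=\av{v|F|v}$ is a positive functional on the commutative algebra $\mathcal B$. It is invariant under $F\mapsto F_t$, the dilation that shrinks supports by $e^{-t}$. Let $F^*$ denote the image of $F$ under the inversion.

For $A,F\in\mathcal B$ and large $t$, we have $\omega(AF_t)=\av{v|A\,e^{-t(D-d_*)}F|v}$. By the Schwarz inequality for $\omega$, this is bounded in $t$. Taking $A=F^*$ shows that $Fv$ has no component with $D<d_*$. Therefore
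\[
\lim_{t\to+\infty}\omega(AF_t)=\av{v|A\,\mathsf PF|v},\qquad\lim_{t\to-\infty}\omega(AF_t)=\av{v|F\,\mathsf PA|v}.
\]
The map $F\mapsto F_1$ is unitary for the scalar product $\omega(FF')$. By von Neumann's ergodic theorem, the Ces\`aro means of its positive powers and of its negative powers have the same limit. Hence
\begin{equation}\label{eq:trace}
\av{v|A\,\mathsf PF|v}=\av{v|F\,\mathsf PA|v}.
\end{equation}
By continuity, \eqref{eq:trace} also holds when $A$ and $F$ are products of $B_j$'s at distinct points.

\textbf{Step 2.} (Holomorphic terms.) Expand $|\varepsilon|^{8h}B_j(z+\frac\varepsilon2)B_j(z-\frac\varepsilon2)$ in $\varepsilon$. Two of its four terms contain no close pair of points. They equal $|\varepsilon|^{8h}$ times a power series, so they contribute nothing to the coefficient of $\varepsilon^4\bar\varepsilon^{\,0}$. By \eqref{eq:ope} and Lemma~\ref{lem:chiral}, that coefficient is
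\begin{align*}
\mathcal Q_1(z)&=\mathcal O(z)+a^2\big[T(z)\bar T(\bar z)+T(-z)\bar T(-\bar z)\big],\\
\mathcal Q_2(z)&=\mathcal O(z)+a^2\big[T(z)T(-z)+\bar T(\bar z)\bar T(-\bar z)\big],
\end{align*}
for $j=1,2$ respectively, where $\mathcal O(z)=O_{4,0}(z)+O_{4,0}(-z)+O_{0,4}(\bar z)+O_{0,4}(-\bar z)$.

Both expressions are holomorphic in $z$. Let $z^{-4}Q_j$ be the part of $\mathcal Q_j(z)$ that commutes with $D$. In \eqref{eq:trace}, take for $F$ one such pair of $B$'s, and for $A$ a product of two such pairs. Extract the coefficients, first in $F$ and then in $A$. This gives
\begin{equation}\label{eq:cyclic}
\av{v,Q_jQ_kQ_i\,v}=\av{v,Q_iQ_jQ_k\,v},\qquad i,j,k\in\{1,2\}.
\end{equation}

\textbf{Step 3.} (The operators $Q_j$.) On the span of $u$ and $v$, set
\[
X=L_{-1}L_1+\bar L_{-1}\bar L_1,\qquad Y=L_{-2}L_2+\bar L_{-2}\bar L_2 .
\]
These are positive multiples of the orthogonal projections onto $v$ and onto $u$, respectively. Symmetric polynomials in $L_0,\bar L_0$ act on this span as scalars.

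Up to polynomials in $L_0$, the zero modes of $\Lambda(z)$ and of $T(z)T(-z)$ are
\[
2\sum_{n>0}L_{-n}L_n\qquad\text{and}\qquad2\sum_{n>0}(-1)^nL_{-n}L_n .
\]
The zero mode of $T(z)\bar T(\bar z)$ is $\sum_nL_n\bar L_{-n}$. On our span, its terms with $n=\pm1$ cancel and its terms with $n=\pm2$ add up to $-Y$. So, up to scalars,
\[
Q_1=4bX+(4b-2a^2)Y,\qquad Q_2=(4b-2a^2)X+(4b+2a^2)Y .
\]
The determinant of this system is $4a^2(a^2-6b)$. It vanishes only for $h=3c/(22-10c)$, which Lemma~\ref{lem:arith} excludes. So $X$ and $Y$ are linear combinations of $1,Q_1,Q_2$.

\textbf{Step 4.} (Conclusion.) By \eqref{eq:cyclic}, $\av{v,YYXv}=\av{v,YXYv}$. This says that
\[
\|v\|^2\|Yv\|^2=\av{v,Yv}^2,
\]
so $Yv$ is a multiple of $v$. Since $Yv=6hu$ and $h>0$, the proof is complete.
\end{proof}

\section{Convergence}\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:c}]
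\textbf{Step 1.} (The exponent.) Apply $L_1$ and $L_2$ to the relation in Proposition~\ref{prop:null}. This gives
\[
L_{-2}\sigma=\frac3{4h+2}L_{-1}^2\sigma,\qquad c=\frac{2h(5-8h)}{2h+1}.
\]
Since $c\geq1/2$, we have $h\geq1/16$. With $z_{ij}=z_i-z_j$, the functions $S^\infty_n=\av{\sigma(z_1)\cdots\sigma(z_n)}$ satisfy the equations of \cite{BPZ},
\begin{equation}\label{eq:bpz}
\frac3{4h+2}\,\partial_i^2S^\infty_n=\sum_{j\neq i}\Big(\frac h{z_{ij}^2}+\frac{\partial_j}{z_{ij}}\Big)S^\infty_n,
\end{equation}
together with their complex conjugates.

For $\mathcal G$ the indicial roots are $0$ and $p_1=(1+8h)/3\in[\frac12,1)$. So $a_{p,\bar p}=0$ unless $p$ and $\bar p$ both lie in $\mathbb N$ or both lie in $p_1+\mathbb N$. We also have $a_{1,0}=0$. The bound $d_0\leq1$ of Lemma~\ref{lem:d0} therefore forces $2p_1\leq1$. We conclude that
\[
h=1/16,\qquad c=1/2 .
\]
This holds in every component, so $c(\infty)=\av{\mathbf c}_\infty=1/2$. Together with \eqref{eq:cfun}, this proves Corollary~\ref{cor:c}.

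\textbf{Step 2.} (All correlations.) We have $S^\infty_2=I_2$. Assume that $S^\infty_{n-2}=I_{n-2}$, and let $F=S_n^\infty-I_n$. By (A6), $F$ solves \eqref{eq:bpz} and the conjugate system.

Near a generic point of the diagonal $z_i=z_j$, both $S^\infty_n$ and $I_n$ have the form $|z_{ij}|^{-1/4}(A+|z_{ij}|B)$, where $A,B$ are convergent power series in $z_{ij},\bar z_{ij}$. For $S^\infty_n$ this follows from Step 1, and for $I_n$ it follows from \eqref{eq:ising}. By the induction hypothesis the constant terms of the two series $A$ agree. The indicial equation then shows that $A\equiv0$ for $F$.

The system \eqref{eq:bpz} expresses each $\partial_i^2$ through derivatives of lower order, so it has finite rank. Hence locally $F=\sum_\alpha f_\alpha\bar g_\alpha$, a finite sum of products of holomorphic solutions, with both families linearly independent. As $F$ is single valued, the span of the $f_\alpha$ is invariant under monodromy. By the previous paragraph, near each diagonal every element of this span is $z_{ij}^{3/8}$ times a holomorphic function.

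So $f_\alpha\prod_{i<j}z_{ij}^{-3/8}$ is single valued and extends to an entire function on $\mathbb C^n$. It is homogeneous of negative degree, and hence zero. Thus $F=0$.

\textbf{Step 3.} (Conclusion.) All large scales are admissible, and every subsequential limit equals $I_n$. This proves \eqref{eq:ising}. By \eqref{eq:potter} and the Gaussian inequality, the fields $\sigma_R$ are tight in $\mathcal S'(\R^2)$, their moments converge, and the limiting moments determine the law.
\end{proof}

\section{Analytic estimates}\label{sec:analytic}

Operator bounds degenerate when two Euclidean times coincide. We remove this degeneracy by using locality and the plurisubharmonicity of $\log|f|$ for holomorphic $f$.

\begin{lemma}\label{lem:group}
Let $A_1,\dots,A_k$ be fields, possibly rescaled, that satisfy bound (i). Let the points $x_j+iy_j$ be at mutual distances at least $d$, where $d\leq1$, and let $|y_j|\leq\tau-d$. Then for complex times $y_j'$ with $|y_j'-y_j|\leq d/20$, the time-ordered product obeys
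\[
\|e^{-\tau H}A_1(x_1,y_1')\cdots A_k(x_k,y_k')e^{-\tau H}\|\leq Cd^{-N}.
\]
The constants depend only on $k$ and on the constants in (i).
\end{lemma}

\begin{proof}
Take a matrix element $f$ between unit vectors created by Euclidean insertions. By locality it is holomorphic in the times $\zeta_j$ on the polydisc of radius $d/20$ around $(y'_j)_j$. By (i),
\[
|f(\zeta)|\leq Cd^{-N}\prod_{i<j}\big(d\wedge|\mathrm{Re}(\zeta_i-\zeta_j)|\big)^{-N}.
\]
The mean of the logarithm of the right side over the distinguished boundary is at most $C+N'\log(1/d)$. This bounds $\log|f(y')|$.
\end{proof}

For $\sigma_R$ we have no operator bound that is uniform in $R$, so mixed correlations need one more argument.

\begin{lemma}\label{lem:halving}
Let $R$ be admissible. A correlation function of $k$ fields $T_R,\bar T_R$ and $n$ fields $\sigma_R$, at mutual distances at least $d$ with $d\leq1$, is bounded by $Cd^{-N}$. Here $C,N$ depend only on $k,n$. All its derivatives are locally bounded, uniformly in $R$.
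\end{lemma}

\begin{proof}
Measure time in units of $R$. By \eqref{eq:Tbound}, the fields $T_R,\bar T_R$ then satisfy (i) uniformly in $R$. Call their positions \emph{marked points}. We argue by induction on $k$. The case $k=0$ follows from the Gaussian inequality and admissibility.

For $k\geq1$, there is a line such that each of its open sides contains fewer than $k/2$ marked points. To find one, rotate a line through a marked point by the angle $\pi$. We may assume that this line is $\{y=0\}$.

Let $c_0\in(0,1)$ be a small constant depending only on $n$. By the pigeonhole principle there is $\rho\in[C^{-1}d,d/40]$ such that no marked point satisfies $c_0\rho<|y|\leq2\rho$. Call a marked point \emph{central} if its time $y_j$ satisfies $|y_j|\leq c_0\rho$.

For $|\zeta|=\rho$, let $m(\zeta)$ be the minimum of $\rho$ and of the distances from $\mathrm{Re}\,\zeta$ to the times of the $\sigma_R$'s. If $c_0$ is small enough, the geometric mean of $m$ over this circle is at least $40c_0\rho$. So there is an outer function $t$ on the disc with $t(0)=1$ and $c_0\rho\,|t|\leq m/40$ on the circle.

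Move each central point to the complex time $\zeta+t(\zeta)y_j$, and call the resulting correlation function $f(\zeta)$. By locality $f$ is bounded and holomorphic in the disc, and $f(0)$ is the quantity we want to estimate.

For $\zeta$ on the circle, $f(\zeta)$ is a matrix element of the product of the central fields between two vectors. These are created by the points above and below the time $\mathrm{Re}\,\zeta$, all of which are at distance at least $m(\zeta)$ from that time. The imaginary part of $\zeta$ only conjugates the product by a unitary.

Apply Lemma~\ref{lem:group} with $\tau=d=m(\zeta)/2$. The squared norms of the two remaining vectors are correlation functions with fewer than $k$ marked points. By induction, $|f(\zeta)|\leq Cm(\zeta)^{-N}$. Averaging $\log|f|$ over the circle proves the bound.

For the derivatives, choose a time direction that separates all the points. Consider a translation of all the points above a given gap. It acts through $e^{-yH+ixP}$ between two vectors whose norms are now bounded. So all derivatives in these two variables are bounded. This holds for each gap, and elliptic regularity then bounds the mixed derivatives.
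\end{proof}

The last lemma uses the notation of Section~\ref{sec:mirrors}.

\begin{lemma}\label{lem:ope}
Let $\Psi_1,\dots,\Psi_k\in\mathcal D$, and let $z_1,\dots,z_k$ be distinct. Let $F(r_1,\dots,r_k)$ be the correlation function with $r_j^D\Psi_j$ placed at $z_j$. Then near the origin $F$ is a convergent power series in the variables $r_j^{1/N_0}$. The coefficient of $\prod_jr_j^{d_j}$ depends only on the components of the $\Psi_j$ with $D=d_j$.
\end{lemma}

\begin{proof}
Put $u_j=r_j^{1/N_0}$, and fix $u_0$ small compared with the distances between the $z_j$. When the other variables lie in an interval $[\varepsilon,u_0/2]$, the function $F$ has the form $\av{\Phi,(u_j/u_0)^{N_0D}\Psi_j}$ with $\Phi$ bounded. So it extends to a bounded holomorphic function of $u_j$ in the disc $|u_j|<u_0$.

Remove the interval $[\varepsilon,u_0/2]$ from this disc. The harmonic measure of the outer circle, seen from $0$, tends to $0$ with $\varepsilon$. By the cross theorem (A7), $F$ is therefore jointly holomorphic near the origin. The last assertion follows from the one-variable representation.
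\end{proof}

These coefficients define correlation functions for arbitrary vectors of $\mathcal F$. By the bound in (A7), they depend linearly and continuously on the values of $F$ on the cross. So they are smooth in the $z_j$, and they inherit the Ward identities, M\"obius covariance and reflection positivity.

\section{Stochastic estimates}\label{sec:stoch}

It remains to prove Proposition~\ref{prop:T}. We first convert Gaussian estimates into operator bounds.

\begin{lemma}\label{lem:refl}
Let $a\leq1$, and let $F$ belong to a fixed finite sum of Wiener chaoses and be measurable in $[-1,1]\times[-a,a]$. Inserting $F$ in the strip $|y|\leq2a$ defines an operator $M$ on $\mathcal H$ with $\|M\|\leq Ca^{-N}\|F\|_{L^2(\vartheta)}$.
\end{lemma}

\begin{proof}
For $n$ a power of $2$, repeated use of the Schwarz inequality gives
\[
\|M\Psi\|\leq\|\Psi\|^{1-1/n}\av{\Psi,(M^*M)^n\Psi}^{1/2n}.
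\]
Let $\Psi$ come from a bounded observable. Then the last bracket is at most a constant times $\E\prod_{j\leq2n}|F_j|$, where the $F_j$ are translates and reflections of $F$.

By (A2) and the checkerboard estimate for the free field \cite{GRS}, this expectation is at most $(C\|F\|_{L^{C/a}(\vartheta)})^{2n}$. Now use Gaussian hypercontractivity and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:T}]
We write $V^{(j)}(w)$ for $\wick{V^{(j)}(\phi(w))}$.

\textbf{Step 1.} (Existence and (i).) Let $g$ be radial, smooth away from $0$, supported in $|z|\leq a/2$, and equal to $-\frac1{2\pi}\log|z|$ near $0$. Then $-\Delta g=\delta_0-k$ with $k$ smooth. The integration by parts formula in (A2) becomes
\begin{equation}\label{eq:ibp}
\E[\phi(z)F]=\E[\xi(z)F]+\E[\mathrm D_{g(z-\cdot)}F],\qquad\xi:=k*\phi-g*V' .
\end{equation}
Apply this formula to each factor of a monomial $\prod_j\phi_\varepsilon(z_j)$, the other observables being at distance more than $a$. The monomial is replaced by a polynomial in the mollifications of
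\begin{equation}\label{eq:blocks}
g(z_i-z_j),\qquad k*g(z_i-z_j),\qquad k*\phi(z_j),\qquad\int\prod_{j\in I}g(z_j-w)\,V^{(|I|)}(w)\,\dd^2w .
\end{equation}
For $(\partial\phi_\varepsilon)^2$ the deterministic terms vanish by rotation symmetry. So for a test function $f$, we may replace $T(f)$ by the random variable
\[
-2\pi\int f(z)\Big[(\partial\xi(z))^2-\mathrm{p.v.}\!\int(\partial g(z-w))^2\,V''(w)\,\dd^2w\Big]\dd^2z .
\]
The kernel $\partial g$ lies in $L^q$ for $q<2$, the covariance of $\vartheta$ lies in every $L^p$ with $p<\infty$, and $f*\mathrm{p.v.}(\partial g)^2$ is smooth. Hence the mollified expressions converge to this variable in every $L^p(\vartheta)$, and its norm is at most $Ca^{-N}\|f\|_{C^1}$. This defines the correlation functions as distributions at distinct points. Symmetry, covariance and reflection positivity hold for $\varepsilon>0$ and pass to the limit.

For any field $A$ and any $f$ supported in $|z|\leq a/2$, Lemma~\ref{lem:refl} now bounds $e^{-2aH}A(f)e^{-2aH}$. Derivatives of $A$ are commutators with $H$ and $P$, and additional factors $e^{-aH}$ absorb them. Sobolev embedding then gives the pointwise bound (i). Smoothness follows by choosing a time direction that separates the points.

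\textbf{Step 2.} (Ward identities.) Let $X$ be a polynomial in smeared fields $\phi(f)$, let $\rho_\varepsilon$ be the mollifier, and let $T_\varepsilon=-2\pi(\partial\phi_\varepsilon)^2$. We have $\dbar T_\varepsilon=-\pi\,\partial\phi_\varepsilon\,\Delta\phi_\varepsilon$, so (A2) gives
\begin{equation}\label{eq:dbarT}
\tfrac1\pi\dbar\,\E[T_\varepsilon X]=\E[\partial\phi_\varepsilon\,(\rho_\varepsilon*\mathrm DX)]-\E[\partial\phi_\varepsilon\,(\rho_\varepsilon*V')X].
\end{equation}
We compare the last expectation with $\partial\,\E[\wick{V(\phi_\varepsilon)}X]=\E[\partial\phi_\varepsilon\,\wick{V'(\phi_\varepsilon)}X]$. In both, apply \eqref{eq:ibp} to $\partial\phi_\varepsilon$.

The terms in which $\mathrm D$ does not act on $V'$ have the same limit $\E[V'(\partial\xi\,X+\partial g*\mathrm DX)]$ in the two cases, because $\partial g\in L^q$. The remaining term vanishes by symmetry in the second expression. In the first expression, tested against $f$, it equals
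\[
\iint f(z)\,(\rho_\varepsilon\,\partial g_\varepsilon)(z-w)\,\E[V''(w)X]\,\dd^2z\,\dd^2w,\qquad g_\varepsilon=\rho_\varepsilon*g .
\]
Near the origin $z\,\partial g_\varepsilon(z)=-\frac1{4\pi}\int_{|w|\leq|z|}\rho_\varepsilon$, so $\int z\rho_\varepsilon\partial g_\varepsilon=-1/(8\pi)$. The moments of $\rho_\varepsilon\partial g_\varepsilon$ against $1$ and $\bar z$ vanish. Hence the displayed term converges to $\frac1{8\pi}\int f\,\partial\E[V''X]$. So the last expectation in \eqref{eq:dbarT} converges to $\frac1\pi\partial\,\E[\Theta X]$, which proves (ii).

Now test \eqref{eq:dbarT} against $(z-a)\theta(|z-a|)$, where $\theta$ is a cutoff function with $\theta'$ supported near the given radius, and subtract the complex conjugate identity. The terms containing $\Theta$ cancel. The terms containing $\mathrm DX$ generate the rotation of the enclosed insertions about $a$. This is \eqref{eq:ward} for polynomials $X$, and Step 1 extends it to all fields.

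\textbf{Step 3.} (Short distances.) Fix $g$ with $a=1/4$, and apply \eqref{eq:ibp} to both factors of a product of two fields at distance of order $y$.

For $\Theta(z)\Theta(w)$ we obtain $24\pi^2\lambda^2g(z-w)^4$, plus lower powers of $g(z-w)$ multiplied by variables that are bounded in $L^2(\vartheta)$. Lemma~\ref{lem:refl} gives the second limit in (iv). The same computation for $\phi(z)\phi(w)$ shows that $G(r)=O(|\log r|)$ near $0$.

For $T(z)T(w)$, smear each factor with a normalized test function at scale $y$, the two supports being disjoint. The double contraction equals
\[
8\pi^2(\partial^2g(z-w))^2=\tfrac12(z-w)^{-4}.
\]
Every other term built from \eqref{eq:blocks} has norm $O(y^{-2}|\log y|^N)$ in $L^2(\vartheta)$. By Lemma~\ref{lem:refl}, this gives the first limit in (iv) in smeared form.

It also gives $\|e^{-yH}T(f)e^{-H}\|\leq Cy^{-2}$ for such $f$, and each derivative of $T$ costs a further factor $C/y$. So the operator valued functions $y^4e^{-H}T(yz)T(yw)e^{-H}$ are locally equicontinuous for $\mathrm{Im}\,z>\mathrm{Im}\,w$. The limit therefore holds pointwise.
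\end{proof}

\appendix
\section{Euclidean fields and Virasoro modules}

We collect the known results used above.

\begin{enumerate}[({A}1)]
\item (\cite{GRS,SG,Ne} and \cite[Chapters 4 and 9--11]{GJ}.) The measure $\nu_\Lambda$ is the limit of its nearest neighbor lattice approximations. Its moments increase with $\Lambda$ and decrease with $\mu$. The limit $\nu$ is Euclidean invariant and reflection positive. It satisfies the Griffiths inequalities and the Gaussian inequality $S_n\leq\sum_{\text{pairings}}\prod S_2$. For products $\phi^A,\phi^B$ of even degree,
\[
0\leq\av{\phi^A\phi^B}-\av{\phi^A}\av{\phi^B}\leq\sum\av{\phi^{A_1}\phi^{B_1}}\av{\phi^{A_2}\phi^{B_2}},
\]
where the sum runs over the splittings of $A$ and of $B$ into two odd parts.

\item (\cite[Chapter 12]{GJ}, \cite{FS}.) There are $p,C<\infty$, locally uniform in $\mu$, such that $|\E F|\leq e^{C|K|}\|F\|_{L^p(\vartheta)}$ whenever $F$ is measurable in a rectangle $K$ with sides at least $1$. For $u\in C_c^\infty$ and $F$ a polynomial in smeared Wick powers,
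\[
\E\big[F\,(-\Delta\phi+\wick{V'(\phi)})(u)\big]=\E[\mathrm D_uF],
\]
where $\mathrm D_u$ is the derivative in the direction $u$.

\item (\cite{GJS}, \cite[Chapters 16--18]{GJ}.) The critical point $\mu_c$ is finite. By the Gaussian inequality, $\chi_\Lambda=\sup_z\int S_{2,\Lambda}(z,\cdot)$ satisfies $|\partial_\mu\chi_\Lambda|\leq\chi_\Lambda^2$. So $1/\chi$ is continuous and $\chi(\mu_c)=\infty$. Exchanging two monotone limits gives $G_\mu\uparrow G_{\mu_c}$ as $\mu\downarrow\mu_c$.

\item (\cite{FQS}.) If $c<1$ and the invariant form on a highest weight Virasoro module is nonnegative, then $c=c_m$ for some $m\geq2$.

\item (\cite{Wa,DLM}.) A weak $L(c,0)$-module is a Virasoro module with two properties: each vector is killed by $L_n$ for large $n$, and the vertex operators of the maximal proper submodule of the vacuum module vanish. For $c=c_m$, every weak module is a direct sum of modules $L(c,h_{r,s})$, with weights in the Kac table
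\[
h_{r,s}=\frac{(r(m+1)-sm)^2-1}{4m(m+1)},\qquad1\leq r\leq m-1,\quad1\leq s\leq m .
\]

\item (\cite[Chapter 12]{DMS}, \cite{AS}.) The functions $I_n$ satisfy \eqref{eq:bpz} with $h=1/16$.

\item (Siciak's cross theorem, see \cite{JP}.) Let $A_j$ be a compact interval in a disc $D_j$, and let $\omega_j$ be the harmonic measure of $\partial D_j$ in $D_j\setminus A_j$, set to $0$ on $A_j$. A bounded separately holomorphic function on $\bigcup_jA_1\times\dots\times D_j\times\dots\times A_k$ extends holomorphically, with the same bound, to $\{\sum_j\omega_j(u_j)<1\}$.
\end{enumerate}

\end{document}
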